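\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb,stmaryrd}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\diverge}{div}
\def\rj{\llbracket\rho\rrbracket}
\def\ep{\varepsilon}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\PP{\mathcal{P}}
\def\KK{\mathcal{K}}
\def\LL{\mathcal{L}}

\title[The viscous Rayleigh--Taylor problem]{The viscous Rayleigh--Taylor problem:\\ spontaneous mixing and the sharp $gt^2$ law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two immiscible, viscous, incompressible fluids under gravity, with the heavier one on top, in two and three dimensions. There is no surface tension and no force other than gravity. Along any sequence of viscosities tending to zero, we construct smooth perturbations of the flat rest state whose amplitude and energy tend to zero, and whose solutions immediately develop a macroscopic mixing zone of width proportional to $gt^2$. Thus the classical growth law of the Rayleigh--Taylor instability is realized by solutions of the Navier--Stokes equations, and the inviscid limit at the flat state is not unique. The largest potential energy that vanishing perturbations can release by time $t$ is exactly $g^3(\rho_+-\rho_-)^3t^4/(96\rho_+\rho_-)$ per unit area. The main step is to construct regular solutions of the inhomogeneous Euler equations with the same behavior. We obtain them from a two-point problem in time, which is coercive in spite of the Kelvin--Helmholtz instability of the flow.
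\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation of the problem in Eulerian coordinates}

This paper concerns the mixing zone that forms when a heavy viscous fluid lies on a light one. The fluids fill $\Omega=\T^{d-1}\times\R$, where $d\in\{2,3\}$ and $\T=\R/\mathbb{Z}$, and $z=x_d$ is the height. They occupy regions $\Omega_\pm(t)$ separated by an interface $\Gamma(t)$, and they have constant densities $\rho_\pm>0$ and viscosities $\mu_\pm>0$. The velocity $u$ and pressure $p$ satisfy
\begin{equation}\label{twophase}
\begin{cases}
\rho_\pm(\partial_tu+u\cdot\nabla u)+\nabla p=\mu_\pm\Delta u-g\rho_\pm e_d,\quad \diverge u=0&\text{in }\Omega_\pm(t),\\
\llbracket u\rrbracket=0,\quad \llbracket pI-\mu\mathbb{D}u\rrbracket n=0&\text{on }\Gamma(t),
\end{cases}
\end{equation}
and $\Gamma(t)$ moves with the fluids. Here $g>0$, $\mathbb{D}u=\nabla u+\nabla u^T$, $n$ is the normal to $\Gamma(t)$, and $\llbracket\cdot\rrbracket$ is the jump across it. We always assume that $\rj=\rho_+-\rho_->0$. The flat rest state
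\[
u=0,\qquad \bar\rho=\rho_+1_{\{z>0\}}+\rho_-1_{\{z<0\}}
\]
is then Rayleigh--Taylor unstable.

\subsection{Reformulation as a single system}

Let $\rho$ and $\mu$ equal $\rho_\pm$ and $\mu_\pm$ in $\Omega_\pm(t)$. After subtracting the hydrostatic pressure of $\bar\rho$, the problem becomes
\begin{equation}\label{NS}
\begin{cases}
\partial_t\rho+\diverge(\rho u)=0,\quad \diverge u=0,\\
\partial_t(\rho u)+\diverge(\rho u\otimes u)+\nabla p=\diverge(\mu\mathbb{D}u)-g(\rho-\bar\rho)e_d .
\end{cases}
\end{equation}
The kinetic energy and the released potential energy are
\[
\KK=\frac12\int_\Omega\rho|u|^2,\qquad
\PP=g\int_\Omega(\bar\rho-\rho)z=g\int_\Omega|\rho-\bar\rho|\,|z| .
\]
Both are nonnegative, and $\KK+\PP$ measures the distance to the flat state.

We consider data with $\rho_0\in\{\rho_-,\rho_+\}$ and $\KK(0)+\PP(0)<\infty$. A \emph{weak solution} is a distributional solution of \eqref{NS} attaining the data, with $\rho\in\{\rho_-,\rho_+\}$, with $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ for all $T$, and with
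\begin{equation}\label{energy}
\KK(t)+\frac12\int_0^t\!\!\int_\Omega\mu|\mathbb{D}u|^2\le \KK(0)+\PP(t)-\PP(0)\quad\text{for a.e. }t .
\end{equation}
This is the class constructed by Lions \cite[Chapter 2]{L}. Our results apply to every weak solution, so uniqueness will play no role.

\subsection{Some previous work}

For small data the viscous problem is well understood. Wang, Tice and Kim \cite{WTK} proved global well-posedness and decay for two layers of finite depth, when either the lighter fluid is on top or the surface tension exceeds a critical value. Nonlinear instability in the opposite regime was proved by Pr\"uss and Simonett \cite{PS} and by Wang and Tice \cite{WT}; see Hwang and Guo \cite{HG} for the inviscid case. These theorems follow a perturbation until it reaches a small fixed size, which takes a time that diverges as the perturbation tends to zero. Recently Gancedo, Granero-Belinch\'on, Hu, Salguero and Yao \cite{GGHSY} proved unbounded growth of the length or curvature of symmetric interfaces in Stokes flow.

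At high Reynolds number the expected behavior is different. A mixing zone should appear whose width is a multiple of $gt^2$. This law goes back to Fermi and von Neumann \cite{FN} and was documented by Read \cite{R} and Youngs \cite{Y}. It does not involve the size of the perturbation. It therefore predicts that infinitesimal perturbations have a macroscopic effect in finite time, in the sense proposed by Lorenz \cite{Lo}; numerical evidence is given in \cite{BBMS}. Linear instability does not account for this. A mode of wavelength $\lambda$ grows at a rate of at most $C\sqrt{g/\lambda}$ and leaves the linear regime at amplitude $\lambda$, so a perturbation of size $\ep$ reaches in this way only the scale $gt^2/\log^2\ep$.

Two kinds of rigorous results bear on the $gt^2$ law. Gebhard, Koluhmb\'an and Sz\'ekelyhidi \cite{GKS} used convex integration to construct weak solutions of the Euler equations that leave the flat state with such a mixing zone; see also \cite{GK,GHK,KO}. These solutions are highly irregular, and they are not known to be limits of viscous or classical solutions. Kalinin, Menon and Wu \cite{KMW}, following Menon and Otto \cite{MO}, proved upper bounds with the $gt^2$ scaling. To our knowledge no matching lower bound was known for any family of Navier--Stokes solutions or classical Euler solutions. The purpose of this paper is to prove one, with the best constant.

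\section{Main results}

\subsection{Notation}

We call a pair $(A,B)$ of positive numbers \emph{admissible} if
\begin{equation}\label{adm}
\rho_-A+\rho_+B=g\rj .
\end{equation}
Its \emph{mixing profile} $\rho_{A,B}(t,z)$ equals $\rho_+$ for $z\ge At^2/2$ and $\rho_-$ for $z\le-Bt^2/2$. In between it is given by
\begin{equation}\label{profile}
\rho_{A,B}=\frac{\rho_+As+\rho_-B(t-s)}{As+B(t-s)}\quad\text{at}\quad z=\frac{As^2-B(t-s)^2}{2},\qquad 0<s<t .
\end{equation}
We also set
\[
E_{A,B}(t)=\frac{g\rj AB}{24}\,t^4,\qquad c_*=\frac{g^3\rj^3}{96\rho_+\rho_-}.
\]
A sequence $(\rho^n,u^n)$ \emph{mixes with profile} $(A,B)$ if, for every $T>0$ and $\varphi\in C_c(\Omega)$,
\begin{equation}\label{mix}
\int_\Omega(\rho^n-\rho_{A,B})\varphi\to0,\qquad \PP^n\to E_{A,B},\qquad \KK^n\to E_{A,B}\qquad\text{in }L^\infty(0,T).
\end{equation}

We write $a\lesssim b$ for $a\le Cb$. In Sections \ref{sec_streams}--\ref{sec_euler} there is a small parameter $\ep$, and constants may depend on everything except $\ep$. For a smooth coefficient $f$, the notation $f=O(\ep^k)$ means that $f$ and each of its derivatives are bounded by $C\ep^k$.

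\subsection{Main theorem with viscosity}

\begin{theorem}\label{main}
Let $d\in\{2,3\}$, let $(A,B)$ be admissible, and let $\mu^n_\pm>0$ be any two sequences tending to zero. There exist smooth connected interfaces $\Gamma^n_0$, with the heavy fluid above and the light fluid below, and divergence-free fields $u_0^n\in C_c^\infty(\Omega)$, such that
\[
\sup_{x\in\Gamma_0^n}|z|+\|u_0^n\|_{L^2}\to0
\]
and the following holds. If $(\rho^n,u^n)$ is any weak solution of \eqref{NS} with these data and viscosities $\mu^n_\pm$, then the sequence $(\rho^n,u^n)$ mixes with profile $(A,B)$.
\end{theorem}

The next bound shows that no solution mixes faster. Estimates of this type are due to \cite{KMW}, and we include a short proof in the form we need.

\begin{theorem}\label{upper}
For any viscosities, every weak solution satisfies
\[
\big(\PP(t)+\KK(0)\big)^{1/4}\le\big(\PP(0)+\KK(0)\big)^{1/4}+c_*^{1/4}\,t\qquad\text{for all }t\ge0 .
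\]
\end{theorem}

Under \eqref{adm}, the product $AB$ takes every value in $(0,g^2\rj^2/(4\rho_+\rho_-)]$. The maximum is reached at $A=g\rj/(2\rho_-)$, $B=g\rj/(2\rho_+)$, and there $E_{A,B}=c_*t^4$. The two theorems therefore give the sharp growth law.

\begin{corollary}
For every $t>0$,
\[
\lim_{\epsilon\to0}\ \sup\PP(t)=\frac{g^3\rj^3}{96\rho_+\rho_-}\,t^4,
\]
where the supremum is over all weak solutions with $\mu_\pm\le\epsilon$ and $\KK(0)+\PP(0)\le\epsilon$. For each $c\in[0,c_*]$ there are solutions with vanishing viscosities and vanishing perturbations for which $\PP(t)\to ct^4$.
\end{corollary}

\begin{Remark}
The flat state solves \eqref{NS} for all viscosities. Theorem \ref{main} thus produces a continuum of inviscid limits from the same limiting data. On no time interval is the solution map continuous at the flat state, in the energy norm, uniformly in the viscosities. The mixing zone of \cite{GKS} is the one with $A=g(\sqrt{\rho_+/\rho_-}-1)$ and $B=g(1-\sqrt{\rho_-/\rho_+})$.
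\end{Remark}

\begin{Remark}
The data are specially prepared. The initial interface has small amplitude but not small slope, and the initial velocity is small in $L^2$ but not uniformly. The solutions dissipate no energy in the limit, whereas observed mixing layers are strongly dissipative. We make no claim about random perturbations, and we do not treat walls or surface tension.
\end{Remark}

\subsection{Main theorem without viscosity}

Consider the inhomogeneous Euler equations
\begin{equation}\label{Euler}
\partial_tr+U\cdot\nabla r=0,\qquad r(\dot U+ge_d)+\nabla p=0,\qquad \diverge U=0,
\end{equation}
where $\dot U=\partial_tU+U\cdot\nabla U$. A solution on $[0,T]$ is \emph{regular} if
\begin{itemize}
\item $\rho_-\le r\le\rho_+$, and $r-\bar\rho$ has bounded support;
\item $r$ and $U$ are bounded and $C^1$ in space, with bounded gradients;
\item $U\in C([0,T];H^1)$ and $\dot U\in L^2(0,T;L^2\cap L^\infty)$.
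\end{itemize}

\begin{theorem}\label{eulerth}
Let $d=2$ and let $(A,B)$ be admissible. There are regular solutions $(r^n,U^n)$ of \eqref{Euler} on $[0,n]$ that mix with profile $(A,B)$ and satisfy
\[
r^n(0)=\bar\rho\ \text{ for }|z|\ge1/n,\qquad \|U^n(0)\|_{L^2}\le1/n .
\]
\end{theorem}

These solutions consist of long interpenetrating fingers of width $\ell\ll1$. Such flows are formally described by multi-stream equations with a common pressure, as in \cite{CGSZ,B2}. The obstacle is that neighboring fingers slide past each other at a speed of order one. The Kelvin--Helmholtz instability can then amplify errors by a factor $e^{C/\ell}$ or more, so an approximate solution says nothing about the Cauchy problem. The proof gets around this in three steps.

First, we find an explicit family of smooth two-stream flows that converges to \eqref{profile}, and whose pressure is \emph{concave} in $z$. Around these flows we build approximate solutions of \eqref{Euler} to any order in $\ell$, in the spirit of Grenier \cite{Gr}.

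Second, we correct the approximate solution by prescribing particle positions at the two ends of the time interval, instead of Cauchy data. This costs nothing, since the theorem asks only that the initial data be small. The two-point problem for the Euler equations was studied by Ebin and Marsden \cite{EM}, and Duchon and Robert \cite{DR} used a boundary value problem in time for vortex sheets. The linearized operator is the second variation of the action. As observed by Brenier \cite{B1}, this is positive when the pressure Hessian is suitably bounded above, whatever the size of the velocity gradient.

Third, we deal with the horizontal part of the pressure Hessian, which in our flow is large and changes sign. We show that its large part sits where the shear is strong, and that there incompressibility suppresses horizontal displacements. The second variation is then coercive uniformly in $\ell$. The linearized problem loses only powers of $\ell$, and a contraction argument gives an exact solution.

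\subsection{Plan of paper}

Section \ref{sec_streams} treats the two-stream flows and their linearization. The approximate solutions are built in Section \ref{sec_approx}. Theorem \ref{eulerth} is proved in Section \ref{sec_euler}, and Theorems \ref{main} and \ref{upper} in Section \ref{sec_visc}. Appendix \ref{app} contains two facts about the transport equation.

\section{Two-stream problems}\label{sec_streams}

In Sections \ref{sec_streams}--\ref{sec_euler} we take $d=2$ and fix an admissible pair $(A,B)$, a time $T>0$ and $\delta\in(0,1)$. We work on the interval $I=[t_0,t_1]=[\delta,\delta+T]$.

\subsection{An explicit family}

Choose $\phi\in C^\infty(\R)$ that vanishes on $(-\infty,0]$, such that $\phi''$ is nondecreasing, positive on $(0,\infty)$, and equal to $1$ on $[\delta,\infty)$. Put $\phi_1=A\phi$ and $\phi_2=B\phi$. By \eqref{adm} we may define
\[
\gamma=\frac{g+A}{\rho_+}=\frac{g-B}{\rho_-}>0 .
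\]
Introduce coordinates $(s_1,s_2)$ on $\{t>0\}$ by
\[
t=s_1+s_2,\qquad z=\phi_1(s_1)-\phi_2(s_2).
\]
Below, $\phi_i$ and its derivatives are evaluated at $s_i$ unless another argument is shown. For $t>0$ we have $W:=\phi_1'+\phi_2'>0$. So this is a smooth change of variables, and $\partial_z=W^{-1}(\partial_{s_1}-\partial_{s_2})$.

We define the velocities, densities and volume coordinates of a falling stream $1$ and a rising stream $2$ by
\begin{equation}\label{base}
\begin{aligned}
v_1&=-\phi_2',&\quad \rho_1&=(g+\phi_1'')/\gamma,&\quad m_1&=\phi_1,\\
v_2&=\phi_1',& \rho_2&=(g-\phi_2'')/\gamma,& m_2&=-\phi_2 .
\end{aligned}
\end{equation}
Their volume fractions are $\alpha_i=\partial_zm_i=\phi_i'/W$. We set $F^0=\gamma\rho_1\rho_2$, which plays the role of $-\partial_zp$, and $D_i=\partial_t+v_i\partial_z$.

\begin{lemma}\label{baselem}
On $I\times\R$ we have $\rho_-\le\rho_i\le\rho_+$, $\partial_z\rho_i\ge0$, and
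\begin{gather}
D_i\rho_i=D_im_i=0,\qquad m_1+m_2=z,\qquad \rho_i(D_iv_i+g)=F^0,\label{twostream}\\
\partial_zF^0=W^{-1}(\rho_2\phi_1'''+\rho_1\phi_2''')\ge0.\label{concave}
\end{gather}
For $z\ge\phi_1(t)$ we have $m_2=v_1=0$, $\rho_1=\rho_+$ and $F^0=g\rho_+$. For $z\le-\phi_2(t)$ we have $m_1=v_2=0$, $\rho_2=\rho_-$ and $F^0=g\rho_-$.
\end{lemma}

\begin{proof}
Applying $\partial_{s_1}$ and $\partial_{s_2}$ to $t$ and $z$ shows that $D_1=\partial_{s_2}$ and $D_2=\partial_{s_1}$. The identities follow by inspection of \eqref{base}, and the inequalities from $0\le\phi''\le1$ and $\phi'''\ge0$. If $z\ge\phi_1(t)$, then $s_2\le0$ and $s_1\ge t\ge\delta$. The other region is symmetric.
\end{proof}

Define the mean density and the energies of this flow by
\[
\rho^\delta=\sum_i\alpha_i\rho_i,\qquad \KK^\delta=\frac12\sum_i\int\alpha_i\rho_iv_i^2\,dz,\qquad \PP^\delta=g\int(\bar\rho-\rho^\delta)z\,dz .
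\]

\begin{lemma}\label{limit}
As $\delta\to0$, uniformly for $t\in[0,T]$, the density $\rho^\delta(\delta+t)$ converges weakly-$*$ to $\rho_{A,B}(t)$, and $\KK^\delta(\delta+t)$ and $\PP^\delta(\delta+t)$ converge to $E_{A,B}(t)$.
\end{lemma}

\begin{proof}
We have $\phi(s)\to s_+^2/2$ in $C^1_{loc}$. At fixed time, $\alpha_i\,dz$ is the image of the measure $\phi_i'(s_i)\,ds_i$. Also $\rho_1=\rho_+$ for $s_1\ge\delta$ and $\rho_2=\rho_-$ for $s_2\ge\delta$, and the remaining values of $s_i$ carry measure at most $C\delta^2$. This gives \eqref{profile} in the limit. It also gives, by \eqref{adm},
\[
\KK^\delta\to\frac{\rho_+AB^2+\rho_-A^2B}{2}\int_0^ts(t-s)^2\,ds=E_{A,B}(t).
\]
Since $\rho^\delta-\bar\rho$ has uniformly bounded support,
\[
\PP^\delta\to g\rj\Big(\int_0^{At^2/2}z\,dz-\int_0^t\frac{As^2-B(t-s)^2}{2}\,As\,ds\Big)=E_{A,B}(t).\qedhere
\]
\end{proof}

\subsection{The linearized problem}

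The linearization of \eqref{twostream} is elliptic in $(t,z)$, but it degenerates to infinite order at the edges of the mixing zone. It reduces to the operator
\[
L=\sum_{i=1}^2\frac1{\rho_i}\big(\phi_i'\,\partial_{s_i}^2+2\phi_i''\,\partial_{s_i}\big),
\]
whose $i$th term involves only $s_i$. Let
\[
\mathcal O=(-\infty,S)^2\setminus(-\infty,\delta/4]^2,\qquad S=t_1+1 .
\]
This open set contains the closed mixing zone $\mathcal Z=\{s_1,s_2\ge0,\ t\in I\}$.

\begin{lemma}\label{degenerate}
For every $f\in C_c^\infty(\mathcal O)$ there is $\omega\in C^\infty(\mathcal O)$ with $L\omega=f$.
\end{lemma}

\begin{proof}
For $\lambda\in(0,1)$ let $L_\lambda=L+\lambda\Delta$. At each point of $\mathcal O$ one coordinate exceeds $\delta/4$. Hence $L_\lambda(e^{s_1}+e^{s_2})\ge c>0$, uniformly in $\lambda$. With the barrier $2e^S-e^{s_1}-e^{s_2}$ we obtain solutions of $L_\lambda\omega^\lambda=f$ that vanish on $\partial\mathcal O$ and are bounded uniformly in $\lambda$. It suffices to bound their derivatives locally, uniformly in $\lambda$.

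Where $s_1,s_2>0$ the operators are locally uniformly elliptic. There the Schauder estimates give the bounds, including up to the flat parts of $\partial\mathcal O$. By symmetry it remains to treat a half-strip $\Sigma=(\delta/4,S)\times(-\infty,\varsigma)$ with $0<\varsigma<\delta/4$.

Put $\omega_k=\partial_{s_2}^k\omega^\lambda$. For fixed $\lambda$ this function is bounded on $\Sigma$, by the Schauder estimates. It satisfies
\[
\big(L_\lambda+b_k(s_2)\partial_{s_2}+c_k(s_2)\big)\omega_k=\partial_{s_2}^kf+\sum_{j<k}c_{kj}(s_2)\,\omega_j ,
\]
where the new coefficients are smooth, independent of $\lambda$, and zero for $s_2\le0$.

Fix $k_0$ and take $\varsigma$ so small that $c_0,\dots,c_{k_0}$ are small on $\Sigma$. Then the operator on the left maps the positive function $2e^S-e^{s_1}$ to a function bounded above by a negative constant, so the maximum principle holds for bounded solutions. Now $\omega_k$ vanishes on the long sides of $\Sigma$, and it is uniformly bounded on the side $s_2=\varsigma$. By induction, $\omega_k$ is uniformly bounded on $\Sigma$ for $k\le k_0$. Finally, $\phi_1'$ is bounded below on $\Sigma$. The equation, viewed as an ordinary differential equation in $s_1$, then bounds the derivatives that involve $s_1$.
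\end{proof}

From now on $R=1+\max_i\phi_i(t_1)$.

\begin{Proposition}\label{lin2}
Let $f_1,f_2,q\in C^\infty(I\times\R)$ vanish for $|z|\ge R$. There are smooth functions $y_1,y_2,F$ of $(t,z)$, vanishing for $|z|\ge R$, such that
\[
\alpha_1y_1+\alpha_2y_2=q,\qquad \rho_iD_i^2y_i-(\partial_zF^0)y_i-F=f_i\quad\text{on }\{\alpha_i>0\},\ i=1,2 .
\]
\end{Proposition}

\begin{proof}
For any $\omega$, the functions $y_1=q+\phi_2'\omega$ and $y_2=q-\phi_1'\omega$ satisfy the first equation. Let $E_i=\rho_iD_i^2y_i-(\partial_zF^0)y_i-f_i$. By \eqref{concave}, the terms containing $\phi_i'''$ cancel in the difference:
\[
E_1-E_2=\rho_1\rho_2L\omega+\rho_1D_1^2q-\rho_2D_2^2q-f_1+f_2 .
\]
By Lemma \ref{degenerate} we can choose $\omega$ so that this vanishes on $\mathcal Z$. We cut $\omega$ off outside $\mathcal Z$ so that it vanishes for $|z|\ge R$. Then $F=\alpha_1E_1+\alpha_2E_2$ equals $E_i$ wherever $\alpha_i>0$.
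\end{proof}

\section{Approximate solutions}\label{sec_approx}

\subsection{A continuum of streams}

To obtain a continuous velocity field we must interpolate between the two streams. Follow stream $i$ from the point $(t_0,b)$. Let $\varrho_i(b)$ and $M_i(b)$ be the conserved values of $\rho_i$ and $m_i$, and let $\Xi_i(b)$ be the height at time $t_1$. Put $b_+=\phi_1(t_0)$ and $b_-=-\phi_2(t_0)$, so that $|b_\pm|\le\max(A,B)\delta^2$.

Stream $1$ carries no volume for $b\le b_-$, and stream $2$ carries none for $b\ge b_+$. We redefine $\varrho_1,\Xi_1$ for $b<b_-$, and $\varrho_2,\Xi_2$ for $b>b_+$, so that all four functions are smooth and
\[
\varrho_i'\ge0,\qquad \Xi_i'>0,\qquad
\varrho_i=\begin{cases}\rho_+,&b\ge2b_+,\\ \rho_-,&b\le2b_-,\end{cases}
\qquad \Xi_i(b)=b\ \text{ for }|b|\ge R .
\]
Lemma \ref{baselem} shows that this is possible.

The streams will be labeled by $a\in\T$. Fix a smooth even function $\theta:\T\to[0,1]$ that equals $0$ near $a=0$ and $1$ near $a=1/2$. Fix smooth even functions $\kappa_1,\kappa_2\ge0$ of integral one, supported in $\{\theta=0\}$ and $\{\theta=1\}$ respectively. Set
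\[
\varrho(a,b)=(1-\theta)\varrho_1+\theta\varrho_2,\qquad \Xi(a,b)=(1-\theta)\Xi_1+\theta\Xi_2 .
\]
A \emph{stream family} is a smooth function $Z(t,a,b)$ on $I\times\T\times\R$ that is even in $a$, has $\partial_bZ>0$, and equals $b$ for $|b|\ge R$. Dots denote time derivatives at fixed labels $(a,b)$.

\begin{lemma}\label{family}
The problem
\[
\varrho(\ddot Z^0+g)=F^0(t,Z^0),\qquad Z^0(t_0)=b,\qquad Z^0(t_1)=\Xi(a,b)
\]
has a unique solution, and this solution is a stream family. It follows stream $1$ when $\theta=0$ and $b\ge b_-$, and stream $2$ when $\theta=1$ and $b\le b_+$.
\end{lemma}

\begin{proof}
Since $F^0$ is bounded and nondecreasing in $z$, this is the Euler--Lagrange equation of a strictly convex coercive functional. Its linearization is invertible. Hence the solution exists, is unique, and depends smoothly on $(a,b)$. Uniqueness identifies it for $|b|\ge R$ and on the two streams. The function $y=\partial_bZ^0$ is positive at $t_0$ and $t_1$, and it satisfies
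\[
-\varrho\ddot y+(\partial_zF^0)y=\varrho^{-1}(\partial_b\varrho)F^0\ge0 .
\]
So $y>0$ by the maximum principle.
\end{proof}

\subsection{The equations in a thin cell}

Let $1/\ep$ be a large integer and set
\[
\ell=\ep^4,\qquad M(a,b)=(1-\ep)\sum_i\kappa_i(a)M_i(b)+\ep b,\qquad J=\partial_bM\ge\ep .
\]
Thus the two main streams carry all but a fraction $\ep$ of the volume.

Given a stream family $Z$, we may use $(t,a,z)$ as coordinates, with $z=Z(t,a,b)$. \emph{Subscripts $a$ and $z$ will always denote derivatives in these coordinates.} With $v=\dot Z$, the time derivative at fixed labels is $D=\partial_t+v\partial_z$. Define, integrating at fixed $(t,z)$,
\[
w=M_z=\frac{J}{\partial_bZ},\qquad m=\int_0^1M\,da,\qquad h=a+\int_0^a(w-m_z)\,da',\qquad \Pi=-\int_0^a\varrho\,w\,D^2h\,da' .
\]
Then $h-a$ is odd and periodic in $a$, and $\Pi$ is even and periodic. For $|z|\ge R$ we have $m=z$ and $Dh=\Pi=0$.

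Suppose that $m=z$. Then $h_a=w>0$, and
\begin{equation}\label{Psi}
\Psi(t,a,b)=(\ell h,Z)
\end{equation}
is a diffeomorphism from $\T\times\R$ onto $(\R/\ell\mathbb{Z})\times\R$. Its Jacobian $\ell J$ does not depend on time, so $\Psi$ is an incompressible flow. Let
\[
G=\varrho(\ddot\Psi+ge_2)=\big(\ell\varrho D^2h,\ \varrho(Dv+g)\big).
\]
For any function $F(t,z)$ we have, at each fixed time,
\begin{equation}\label{oneform}
G\cdot d\Psi=-\ell^2d\Pi+(F+\mathcal R)\,dz,\qquad \mathcal R:=G_2-F+\ell^2\big(\Pi_z+\varrho h_zD^2h\big).
\end{equation}
So $\Psi$ is an Euler flow with density $\varrho$ if $\mathcal R=0$.

\subsection{Expansion to all orders}

\begin{Proposition}\label{approx}
Let $N\ge7$. For all small $\ep$ there are a stream family $Z$ and a function $F(t,z)$ such that
\[
m=z,\qquad Z=Z^0+O(\ep),\qquad F=F^0+O(\ep),\qquad \mathcal R=O(\ep^{N+1}),
\]
and $\mathcal R=0$ for $|z|\ge R$.
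\end{Proposition}

\begin{proof}
Insert $Z=\sum_{j=0}^N\ep^jZ^j$ and $F=\sum_{j=0}^N\ep^jF^j$, where for $j\ge1$ the functions $Z^j$ and $F^j$ vanish for $|b|\ge R$ and $|z|\ge R$ respectively. Then $m-z$ and $\mathcal R$ depend smoothly on $\ep$ near $\ep=0$, and they vanish for $|z|\ge R$.

At $\ep=0$ we have $\mathcal R=0$ by Lemma \ref{family}. By the same lemma and the monotonicity of $Z^0$, we have $M_i=m_i(t,z)$ for all $z$ when $a$ is in the support of $\kappa_i$. Hence $m=m_1+m_2=z$ and $w=\sum_i\kappa_i\alpha_i$ at $\ep=0$.

A variation $Z'$ of $Z$ changes $M$ at fixed $z$ by $-wZ'$. The coefficients of $\ep^j$ therefore vanish if
\begin{equation}\label{orderj}
\varrho\ddot Z^j-(\partial_zF^0)Z^j-F^j=f^j,\qquad \sum_i\alpha_i\int_0^1\kappa_iZ^j\,da=q^j .
\end{equation}
Here we use the coordinates defined by $Z^0$. The sources $f^j(t,a,z)$ and $q^j(t,z)$ are determined by the terms of lower order. They are smooth, even in $a$, and zero for $|z|\ge R$.

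Apply Proposition \ref{lin2} with $f_i=\int\kappa_if^j\,da$ and $q=q^j$, and call the result $y_1,y_2,F^j$. Define $Z^j$ by the first equation in \eqref{orderj}, which is a linear ordinary differential equation in $t$, with the data
\[
Z^j=(1-\theta)y_1+\theta y_2,\qquad \dot Z^j=(1-\theta)D_1y_1+\theta D_2y_2\qquad\text{at }t=t_0 .
\]
Then $Z^j$ is even in $a$ and vanishes for $|b|\ge R$. The set $\{\alpha_i>0\}$ is a union of trajectories of stream $i$. Along them $\int\kappa_iZ^j\,da$ and $y_i$ solve the same equation with the same data, so they coincide. This gives the second equation in \eqref{orderj}.

We now have $m=z+O(\ep^{N+1})$ and $\mathcal R=O(\ep^{N+1})$. Finally, replace $Z$ by $m(t,Z)$. The new family satisfies $m=z$ exactly, and $\mathcal R$ changes by $O(\ep^{N+1})$.
\end{proof}

For the family just constructed, $v$, $h-a$, $w$ and $\varrho$ are $O(1)$. Since $N\ge7$, we also have
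\begin{equation}\label{facts}
\ep\lesssim w\lesssim1,\qquad Dw=-v_zw,\qquad G_2=F+O(\ell^2),\qquad G_2\gtrsim1,\qquad F_z\ge-C\ep .
\end{equation}

\section{Case without viscosity: Proof of Theorem \ref{eulerth}}\label{sec_euler}

Let $\Psi$ be given by \eqref{Psi} and Proposition \ref{approx}, with $N$ to be chosen. Write $\{f,k\}=\partial_af\,\partial_bk-\partial_bf\,\partial_ak$ for the bracket in the labels. Call a vector field \emph{symmetric} if its first component is odd in $a$ and its second is even. We seek $\Phi=\Psi+\xi$, with $\xi$ symmetric, such that
\begin{equation}\label{lagr}
\{\Phi_1,\Phi_2\}=\ell J,\qquad \sum_i\big\{\varrho(\ddot\Phi+ge_2)_i,\Phi_i\big\}=0 .
\end{equation}
These equations are quadratic in $\xi$. By \eqref{oneform} they read
\begin{equation}\label{quad}
\LL_1\xi=-\{\xi_1,\xi_2\},\qquad \LL_2\xi=-\{\mathcal R,Z\}-\sum_i\{\varrho\ddot\xi_i,\xi_i\},
\end{equation}
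where
\[
\LL_1\xi=\{\xi_1,\Psi_2\}+\{\Psi_1,\xi_2\},\qquad \LL_2\xi=\sum_i\big(\{\varrho\ddot\xi_i,\Psi_i\}+\{G_i,\xi_i\}\big).
\]

\subsection{The linearized problem}

\subsubsection{Coercivity}

For a function $\chi$ that is odd in $a$, define the symmetric field
\[
\mathcal N\chi=J^{-1}\big(\{\chi,\Psi_1\},\{\chi,\Psi_2\}\big).
\]
It is divergence-free in physical space, so $\LL_1\mathcal N\chi=0$. Let $\mathcal V=H^1_0(I;H^1_{\rm odd}(\T\times\R))$. Poincar\'e's inequality holds in this space because its elements are odd in $a$.

Write
\[
\langle f\rangle=\int f\,J\,da\,db\,dt=\int f\,w\,da\,dz\,dt,\qquad \|f\|^2=\langle|f|^2\rangle .
\]
Let $\chi'\in\mathcal V$ and $\xi'=\mathcal N\chi'$. Integrating by parts, we find
\begin{equation}\label{Qdef}
\int\chi'\,\LL_2\xi\;da\,db\,dt=Q(\xi,\xi'):=\big\langle\varrho\,D\xi\cdot D\xi'+\xi\cdot(\xi'\cdot\nabla)G\big\rangle ,
\end{equation}
where $\nabla$ is the gradient in physical space.

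For $\xi=\mathcal N\chi$ put $\nu=\xi_1-\ell h_z\xi_2$. This is the component of $\xi$ across the streams. In the coordinates $(t,a,z)$,
\begin{equation}\label{chi}
\chi_a=w\xi_2,\qquad \ell\chi_z=-\nu,\qquad \xi\cdot\nabla=\xi_2\partial_z+\frac{\nu}{\ell w}\partial_a .
\end{equation}
If $\chi\in\mathcal V$, then $\xi$ vanishes at $t_0$, so $\|\xi\|\lesssim\|D\xi\|$.

The first lemma says that horizontal displacements are costly where there is shear.

\begin{lemma}\label{shear}
For $\chi\in\mathcal V$ and $\xi=\mathcal N\chi$ we have $\|v_a\xi_1\|\lesssim(\ell/\ep)^{1/2}\|D\xi\|$.
\end{lemma}

\begin{proof}
We may take $\chi$ smooth and compactly supported. Let $\eta=D\chi$. The identities $\partial_aD=D\partial_a+v_a\partial_z$ and $\partial_zD=D\partial_z+v_z\partial_z$, together with \eqref{chi}, give
\begin{equation}\label{eta}
\ell\eta_a=\ell D(w\xi_2)-v_a\nu,\qquad \ell\eta_z=-D\nu-v_z\nu .
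\end{equation}
In particular $|\ell\eta_a|+|\ell\eta_z|\lesssim|\xi|+|D\xi|$. Multiplying the first identity in \eqref{eta} by $v_a\nu=-\ell v_a\chi_z$, we get
\[
v_a^2\nu^2=\ell\,v_a\nu\,D(w\xi_2)+\ell^2v_a\chi_z\eta_a .
\]
Two integrations by parts show that
\[
\int v_a\chi_z\eta_a\,da\,dz=\int\big(v_a\chi_a\eta_z+v_{aa}\chi\eta_z-v_{az}\chi\eta_a\big)\,da\,dz .
\]
The factor $\chi_z$ has disappeared from the right side. Since $\chi$ is odd, $\int\chi^2\,da\le\int\chi_a^2\,da\lesssim\int|\xi|^2\,da$. Therefore
\[
\int v_a^2\nu^2\,da\,dz\,dt\lesssim\ell\int\big(|\xi|^2+|D\xi|^2\big)\,da\,dz\,dt\lesssim\frac\ell\ep\|D\xi\|^2 .
\]
The lemma follows because $w\lesssim1$ and $|\xi_1-\nu|\lesssim\ell|\xi|$.
\end{proof}

\begin{Proposition}\label{coercive}
For small $\ep$ and all $\chi\in\mathcal V$, the field $\xi=\mathcal N\chi$ satisfies $Q(\xi,\xi)\gtrsim\|D\xi\|^2$.
\end{Proposition}

\begin{proof}
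By \eqref{facts} we have $(G_2)_a=O(\ell^2)$, while $G_1=\ell\varrho D^2h$. Hence \eqref{chi} gives
\begin{equation}\label{hess}
\xi\cdot(\xi\cdot\nabla)G\ge F_z\xi_2^2+\frac{(\varrho D^2h)_a}{w}\,\xi_1^2-C\frac{\ell}{\ep}|\xi|^2 .
\end{equation}

We next compute the coefficient of $\xi_1^2$. Since $h_a=w$,
\[
(D^2h)_a=D^2w+D(v_ah_z)+v_a(Dh)_z .
\]
Differentiating $G_2=\varrho(Dv+g)$ in $a$, and using $G_2\gtrsim1$, we get
\[
\varrho_a=-\frac{\varrho^2}{G_2}\,(Dv_a+v_zv_a)+O(\ell^2).
\]
Consequently there are coefficients $k_1,k_2=O(1)$ such that
\begin{equation}\label{coef}
(\varrho D^2h)_a=\varrho D^2w+k_1Dv_a+k_2v_a+O(\ell^2).
\end{equation}

The derivative $D$ is antisymmetric for $\langle\cdot\rangle$ on functions that vanish at $t_0$ and $t_1$. Also $D\varrho=0$ and $Dw=-v_zw$. So the first term in \eqref{coef} completes a square:
\[
\Big\langle\varrho|D\xi_1|^2+\varrho\frac{D^2w}{w}\xi_1^2\Big\rangle=\big\langle\varrho\,|D\xi_1+v_z\xi_1|^2\big\rangle\gtrsim\|D\xi_1\|^2 .
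\]
The last step is Gronwall's inequality along trajectories, with $v_z=O(1)$ and $\xi_1(t_0)=0$.

In the next two terms we integrate by parts in time and apply Lemma \ref{shear}:
\[
\Big|\Big\langle\frac{k_1Dv_a+k_2v_a}{w}\,\xi_1^2\Big\rangle\Big|
=\Big|\Big\langle v_a\Big[\frac{k_2\xi_1^2}{w}-D\Big(\frac{k_1\xi_1^2}{w}\Big)\Big]\Big\rangle\Big|
\lesssim\frac1\ep\|v_a\xi_1\|\,\|D\xi\|\lesssim\frac{\ell^{1/2}}{\ep^{3/2}}\|D\xi\|^2 .
\]
Finally, $F_z\ge-C\ep$ and $\ell=\ep^4$. Inserting these bounds into \eqref{Qdef} and \eqref{hess}, we obtain $Q(\xi,\xi)\ge(c-C\ep^{1/2})\|D\xi\|^2$.
\end{proof}

\subsubsection{Solvability}

In this subsection, Sobolev spaces, gradients and divergences refer to the labels $(a,b)\in\T\times\R$. Let $\mathcal X$ be the space of symmetric fields in $H^2(I;H^4)$. Let $\mathcal Y$ be the space of pairs $(\Theta,f)$, with $\Theta$ symmetric and $f$ odd in $a$, normed by
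\[
\|\Theta\|_{H^2(I;L^2)}+\|\diverge\Theta\|_{H^2(I;H^3)}+\|f\|_{L^2(I;H^3)} .
\]

\begin{Proposition}\label{solve}
There is an integer $K\ge0$, independent of $N$, with the following property. For small $\ep$ there is a linear map $\mathcal S:\mathcal Y\to\mathcal X$, with $\|\mathcal S\|\lesssim\ep^{-K}$, such that $\xi=\mathcal S(\Theta,f)$ solves
\[
\LL_1\xi=\diverge\Theta,\qquad \LL_2\xi=f .
\]
\end{Proposition}

\begin{proof}
In this proof $K$ may increase from line to line. The functions $\nabla\Psi$, $G$, $\varrho$ and $J$ are $O(1)$, and $\det\nabla\Psi=\ell J\ge\ep^5$. So any fixed number of derivatives of the coefficients below is bounded by $C\ep^{-K}$. Only $C$ depends on $N$.

\emph{Step 1. The first equation.} For every field $\zeta$ we have the Piola identity
\[
\LL_1\big((\ell J)^{-1}(\nabla\Psi)\zeta\big)=\diverge\zeta .
\]
Let $\zeta$ be the orthogonal projection of $\Theta$ onto gradients. By the Fourier transform, $\|\zeta\|_{H^4}\lesssim\|\Theta\|_{L^2}+\|\diverge\Theta\|_{H^3}$. Thus $\xi^*=(\ell J)^{-1}(\nabla\Psi)\zeta$ lies in $\mathcal X$, obeys the required bound, and solves the first equation. It remains to solve
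\begin{equation}\label{chieq}
\LL_2\mathcal N\chi=\tilde f:=f-\LL_2\xi^*\in L^2(I;H^3),
\end{equation}
where $\tilde f$ is odd, and to set $\xi=\xi^*+\mathcal N\chi$.

\emph{Step 2. Weak solution.} The form $Q(\mathcal N\chi,\mathcal N\chi')$ can be written as
\[
\mathfrak q(\chi,\chi')=\sum_{i,j\in\{0,1\}}\int\mathsf A_{ij}\nabla\partial_t^i\chi\cdot\nabla\partial_t^j\chi'\;da\,db\,dt ,
\]
with smooth matrices $\mathsf A_{ij}$ and $\mathsf A_{11}\gtrsim\ep^K$. By Proposition \ref{coercive}, $\mathfrak q(\chi,\chi)\gtrsim\ep^K\|\chi\|_{\mathcal V}^2$. In view of \eqref{Qdef}, the Lax--Milgram theorem gives a solution $\chi\in\mathcal V$ of \eqref{chieq}.

\emph{Step 3. Regularity.} The operator $\Lambda=(1-\Delta)^{1/2}$ preserves oddness. For $1\le j\le4$ we test \eqref{chieq} with $\Lambda^{2j}\chi$. This is justified by first solving the problem among functions with bounded Fourier support. The commutator of $\Lambda^j$ with $\mathsf A_{ik}$ has order $j-1$, so
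\[
\ep^K\|\Lambda^j\chi\|_{\mathcal V}^2\lesssim\Big(\|\tilde f\|_{L^2(I;H^{j-1})}+\ep^{-K}\|\Lambda^{j-1}\chi\|_{\mathcal V}\Big)\|\Lambda^j\chi\|_{\mathcal V}.
\]
By induction, $\|\chi\|_{H^1(I;H^5)}\lesssim\ep^{-K}\|\tilde f\|_{L^2(I;H^3)}$. Equation \eqref{chieq} now bounds $\diverge(\mathsf A_{11}\nabla\ddot\chi)$ in $L^2(I;H^3)$. Elliptic regularity for odd functions bounds $\ddot\chi$ in $L^2(I;H^5)$, again with a loss $\ep^{-K}$. Hence $\mathcal N\chi\in\mathcal X$ with the required estimate.
\end{proof}

\subsection{The nonlinear problem}

\begin{proof}[Proof of Theorem \ref{eulerth}]
\emph{Step 1. Fixed point.} Take $N=2K+7$. Since $H^3$ is an algebra,
\[
\mathcal B(\xi,\xi')=\Big((\xi_1\partial_b\xi'_2,\,-\xi_1\partial_a\xi'_2),\ \sum_i\{\varrho\ddot\xi_i,\xi'_i\}\Big)
\]
is a bilinear map $\mathcal X\times\mathcal X\to\mathcal Y$, bounded uniformly in $\ep$. The divergence of its first entry is $\{\xi_1,\xi_2'\}$. Hence \eqref{quad} holds if
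\[
\xi=-\mathcal S\big(\mathcal B(\xi,\xi)+(0,\{\mathcal R,Z\})\big).
\]
The function $\{\mathcal R,Z\}$ is odd, is $O(\ep^{2K+8})$, and is supported in $|b|\le R$. For small $\ep$, the contraction mapping principle gives a solution with $\|\xi\|_{\mathcal X}\lesssim\ep^{K+8}$.

\emph{Step 2. The Euler flow.} We have $|(\nabla\Psi)^{-1}|\lesssim\ep^{-5}$ and $\mathcal X\subset C^1(I;C^2_b)$. So $\Phi=\Psi+\xi$ is a $C^2$ diffeomorphism at each time. Put
\[
r=\varrho\circ\Phi^{-1},\qquad U=\dot\Phi\circ\Phi^{-1}.
\]
Then $r$ is transported by $U$, and the first equation in \eqref{lagr} gives $\diverge U=0$. The second says that the form $\varrho(\ddot\Phi+ge_2)\cdot d\Phi$ is closed. Its $da$ component is odd in $a$, so it is exact. Thus $(r,U)$ solves \eqref{Euler}. Since $1/\ell$ is an integer, it is a solution on $\Omega$. It is regular because $\xi\in\mathcal X$ and $\Psi$ is smooth and stationary for $|b|\ge R$.

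\emph{Step 3. Limits.} Let $\ep\to0$ with $\delta$ fixed. Then $\Phi_2\to Z^0$, $\dot\Phi\to(0,\dot Z^0)$ and $J\to\sum_i\kappa_iM_i'$ uniformly, and $\dot\xi\to0$ in $C(I;L^2)$. The solution has horizontal period $\ell\to0$. Changing variables to the labels, we find that uniformly on $I$
\[
r\overset{*}{\rightharpoonup}\rho^\delta,\qquad \KK\to\KK^\delta,\qquad \PP\to\PP^\delta .
\]
For the last limit we used that $r-\bar\rho$ has uniformly bounded support. Moreover, $r(t_0)=\bar\rho$ for $|z|\ge2\max(A,B)\delta^2+o(1)$.

Now shift time by $\delta$. For $T=n$, choose first $\delta$ and then $\ep$ small enough. Lemma \ref{limit}, which includes $\KK^\delta(\delta)\to0$, gives the theorem.
\end{proof}

\section{Case with viscosity: Proof of Theorems \ref{main} and \ref{upper}}\label{sec_visc}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $\vartheta=(\rho-\rho_-)/\rj$, and let $\alpha(t,z)$ be its horizontal average. Given $H>0$, define $k(z)\in[0,1]$ by
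\[
\frac{k^2}{\rho_-}-\frac{(1-k)^2}{\rho_+}=\frac zH\qquad\text{for }-\frac H{\rho_+}\le z\le\frac H{\rho_-},
\]
with $k=0$ below this interval and $k=1$ above it. The horizontal average of $u_d$ vanishes. So Lemma \ref{potential} gives $\PP'=-g\rj\int(\vartheta-k)u_d$. By the Cauchy--Schwarz inequality,
\[
|\PP'|^2\le2(g\rj)^2\KK\int_\R\Big(\alpha\frac{(1-k)^2}{\rho_+}+(1-\alpha)\frac{k^2}{\rho_-}\Big)dz .
\]
By the choice of $k$, the integrand is at most
\[
\min\Big\{\frac{k^2}{\rho_-},\frac{(1-k)^2}{\rho_+}\Big\}+\big|\alpha-1_{\{z>0\}}\big|\,\frac{|z|}H .
\]
Using $k$ as the variable of integration, one finds that the first term has integral $H/(6\rho_+\rho_-)$. The second has integral $\PP/(g\rj H)$. Minimizing over $H$, we obtain
\[
|\PP'|\le4c_*^{1/4}\KK^{1/2}\PP^{1/4}.
\]
By \eqref{energy}, $\KK\le y:=\PP+\KK(0)$. Hence $y'\le4c_*^{1/4}y^{3/4}$, and the theorem follows by integration.
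\end{proof}

\subsection{Stability of regular solutions}

The density of a regular Euler solution is continuous, while the viscous problem has only two densities. We bridge the gap with an initial interface that oscillates far below the viscous scale. If $d=3$, we regard a two-dimensional solution as independent of $x_2$.

\begin{Proposition}\label{stab}
Let $(r,U)$ be a regular solution of \eqref{Euler} on $[0,T]$, with energies $\KK$ and $\PP$. There is a constant $C$ with the following property. Fix viscosities $0<\mu_\pm\le\bar\mu\le1$. Let $(\rho^k,u^k)$ be weak solutions with these viscosities, such that $\rho_0^k=\bar\rho$ outside a fixed bounded set, $\rho_0^k\overset*\rightharpoonup r(0)$, and $u_0^k\to U(0)$ in $L^2$. Then for every $\varphi\in C_c(\Omega)$,
\[
\limsup_{k\to\infty}\Big\|\,\Big|\int(\rho^k-r)\varphi\Big|+|\KK^k-\KK|+|\PP^k-\PP|\,\Big\|_{L^\infty(0,T)}\le C(1+\|\varphi\|_{L^2})\,\bar\mu^{1/2}.
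\]
\end{Proposition}

\begin{proof}
By Theorem \ref{upper} and \eqref{energy}, $\KK^k$ and $\PP^k$ are bounded on $[0,T]$. Since the viscosities are fixed, $u^k$ is also bounded in $L^2(0,T;H^1)$.

\emph{Step 1. The oscillating part of the density.} Let $\tilde\rho^k$ be the function obtained by transporting $r(0)$ with $u^k$, and let $\theta^k=\rho^k-\tilde\rho^k$. Then $\theta^k$ is bounded and solves $\partial_t\theta^k+\diverge(\theta^ku^k)=0$.

Along a subsequence, $\theta^k\to\theta$ in $C([0,T];H^{-1}_{loc})$ and $u^k\rightharpoonup u$ in $L^2(0,T;H^1)$. The products therefore converge in distributions, and $\theta$ is transported by $u$ with zero data. By Lemma \ref{DL}, $\theta=0$. So the whole sequence $\theta^k$ tends to zero in $C([0,T];H^{-1}_{loc})$. Lemma \ref{potential} also gives $\int|\theta^k||z|\lesssim1$.

It follows that $\theta^k\rightharpoonup0$ in $L^2$, uniformly in time, and that
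\begin{equation}\label{osc}
\sup_{t\le T}\Big|\int_0^t\!\!\int\theta^k(\dot U+ge_d)\cdot(u^k-U)\Big|\to0 .
\end{equation}
Indeed, the region $|z|>L$ contributes at most $CL^{-1/2}$. On $|z|\le L$ we approximate $\dot U$ in $L^2_{t,x}$ by a smooth field, and use the bound for $u^k-U$ in $L^2(0,T;H^1)$.

\emph{Step 2. Relative energy.} We drop the index $k$ and put $V=u-U$. Test the momentum equation in \eqref{NS} with $U$, the continuity equation with $|U|^2/2$, and the momentum equation in \eqref{Euler} with $V$. Combining these with \eqref{energy} and Lemma \ref{potential}, we obtain for a.e.\ $t$
\[
\Big[\frac12\int\rho|V|^2\Big]_0^t\le-\int_0^t\!\!\int\Big(\rho V\cdot(V\cdot\nabla U)+(\rho-r)(\dot U+ge_d)\cdot V+\frac\mu2\,\mathbb{D}u:\mathbb{D}V\Big).
\]
Here $-\mathbb{D}u:\mathbb{D}V\le|\mathbb{D}U|^2/4$, and $\rho-r=\theta+(\tilde\rho-r)$. The function $\tilde\rho-r$ has zero data and is transported by $u$ with source $-V\cdot\nabla r$. By Lemma \ref{DL},
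\[
\|(\tilde\rho-r)(t)\|_{L^2}\le\|\nabla r\|_{L^\infty}\int_0^t\|V\|_{L^2}.
\]
Gronwall's inequality and \eqref{osc} now give
\[
\limsup_{k\to\infty}\Big(\|u^k-U\|_{L^\infty(0,T;L^2)}+\|\tilde\rho^k-r\|_{L^\infty(0,T;L^2)}\Big)\le C\bar\mu^{1/2},
\]
with $C$ independent of the viscosities. Together with $\theta^k\rightharpoonup0$, this yields the claims for the density and the kinetic energy. The claim for the potential energy follows from the formula for $\PP'$ in Lemma \ref{potential}, since $\PP^k(0)\to\PP(0)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(r^j,U^j)$ be the solutions given by Theorem \ref{eulerth}. We first approximate their data.

Fix $j$. For $k\ge3$ put
\[
\vartheta_k=\frac1k+\Big(1-\frac2k\Big)\frac{r^j(0)-\rho_-}{\rj},
\]
which takes values in $(0,1)$. Let the heavy fluid fill the region $\{z>1/j\}$ and the $k$ disjoint teeth
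\[
\Big\{|z|\le\frac1j,\ \ \Big|x_1-\frac ik\Big|<\frac{\vartheta_k(i/k,z)}{2k}\Big\},\qquad i=1,\dots,k .
\]
Smooth the boundary of this region slightly. We obtain smooth connected interfaces in $\{|z|\le2/j\}$ whose densities converge weakly-$*$ to $r^j(0)$ as $k\to\infty$. Choose also divergence-free fields in $C_c^\infty(\Omega)$ that converge to $U^j(0)$ in $L^2$ and have norm at most $2/j$.

Let $(\varphi_i)$ be a sequence in $C_c(\Omega)$ that is dense in $L^1$. By Proposition \ref{stab} there are numbers $\bar\mu_j\downarrow0$ with the following property. Whenever $\mu_\pm\le\bar\mu_j$, there is a $k$ such that every weak solution with the $k$th data satisfies
\[
\max_{i\le j}\Big|\int(\rho-r^j)\varphi_i\Big|+|\KK-\KK^j|+|\PP-\PP^j|\le\frac1j\qquad\text{a.e. on }[0,j].
\]
Indeed, if no such $k$ existed, we could select one solution for each $k$ and contradict the proposition.

For large $n$, let $j(n)$ be the largest $j$ with $\mu^n_\pm\le\bar\mu_j$, and take the corresponding data. Then $j(n)\to\infty$. Since $(r^j,U^j)$ mixes with profile $(A,B)$, so does $(\rho^n,u^n)$.
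\end{proof}

\appendix

\section{Analytic tools}\label{app}

The first lemma is the theorem of DiPerna and Lions \cite{DL}.

\begin{lemma}\label{DL}
Let $u\in L^1(0,T;H^1(\Omega))$ be divergence-free. For bounded initial data, the equation $\partial_t\theta+\diverge(\theta u)=0$ has a unique bounded solution. This solution lies in $C([0,T];L^1_{loc})$ and respects the bounds of its data. If $\theta$ is a bounded solution of $\partial_t\theta+\diverge(\theta u)=f$ with $\theta(0)\in L^2$ and $f\in L^1(0,T;L^2)$, then $\|\theta(t)\|_{L^2}\le\|\theta(0)\|_{L^2}+\int_0^t\|f\|_{L^2}$.
\end{lemma}

\begin{lemma}\label{potential}
Let $u\in L^\infty(0,T;L^2(\Omega))$ be divergence-free. Let $\rho$ be transported by $u$, with $\rho_-\le\rho\le\rho_+$ and $\PP(0)<\infty$. Then $\PP$ is bounded on $[0,T]$ in terms of $\PP(0)$, $T$ and the norm of $u$. Moreover,
\[
\|\rho-\bar\rho\|_{L^1}\lesssim\PP^{1/2},\qquad \PP'=g\int_\Omega(\bar\rho-\rho)u_d .
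\]
\end{lemma}

\begin{proof}
The horizontal average of $u_d$ is independent of $z$ and square integrable, so it vanishes. Hence, for every compactly supported Lipschitz function $\varphi(z)$,
\[
\frac d{dt}\int(\bar\rho-\rho)\varphi=\int(\bar\rho-\rho)u_d\,\varphi' .
\]
Take $\varphi=z_L\,(1-|z|/L')_+$, where $z_L=\max(-L,\min(z,L))$, and let $L'\to\infty$. The term in which the cutoff is differentiated is at most $CL/\sqrt{L'}$. By monotone convergence, $\PP_L=g\int(\bar\rho-\rho)z_L$ satisfies
\[
\PP_L'=g\int_{|z|<L}(\bar\rho-\rho)u_d .
\]
Splitting the integral at $|z|=\PP_L^{1/2}$ shows that $\int_{|z|<L}|\rho-\bar\rho|\lesssim\PP_L^{1/2}$. Therefore $|\PP_L'|\lesssim\PP_L^{1/4}\|u\|_{L^2}$, and $\PP_L$ is bounded uniformly in $L$. Let $L\to\infty$.
\end{proof}

\end{document}
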